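\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newenvironment{proof*}{\vskip 2mm\noindent {}}{$\hfill \Box$ \vskip 2mm}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\Dd}{\mathbb D}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Kk}{\mathbb K}
\newcommand{\calo}{\mathcal O}
\newcommand{\calr}{\mathcal R}
\newcommand{\caln}{\mathcal N}
\newcommand{\cals}{\mathcal S}
\newcommand{\calj}{\mathcal J}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hol}{\operatorname{Hol}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\pagestyle{plain}

\title{Decrease of holomorphic functions and Lang's conjecture in maximal Albanese dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
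We prove that a projective manifold of general type and maximal Albanese dimension is Kobayashi hyperbolic modulo a proper subvariety, as conjectured by Lang. This was known for subvarieties of abelian varieties, and in general for entire curves only. More precisely, for any variety which is finite over a semi-abelian variety, we determine the compact sets for which the holomorphic disks centered in the set form a normal family. The proof limits the decrease of an auxiliary function by means of a positive harmonic function, once a neighborhood of the zeros of its denominator has been discarded.
\end{abstract}

\maketitle

\section{Definitions and previous results}

We write $\Dd_\tau=\{|z|<\tau\}$ and $\Dd=\Dd_1$. Varieties are reduced and irreducible, and complex unless another field is named. The question studied here is how large a holomorphic disk through a given point of a variety $X$ can be. This is measured by the Kobayashi pseudodistance $d_X$, the largest pseudodistance for which no holomorphic map from $\Dd$ to $X$ increases the Poincar\'e distance.

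\begin{definition}
$X$ is {\em pseudo-Kobayashi hyperbolic} if there is a Zariski closed set $\Delta\ne X$ such that $d_X(p,q)>0$ whenever $p\notin\Delta$ and $q\neq p$.
\end{definition}

Lang \cite{La} conjectured that projective varieties of general type have this property. For open varieties one uses {\em log general type}: a desingularization has a smooth compactification, with simple normal crossing boundary $\partial$, on which the canonical class plus $\partial$ is big. A point counts as being of log general type.

A semi-abelian variety is an extension of an abelian variety by $(\Cc^*)^t$. A projective manifold has {\em maximal Albanese dimension} if it has a morphism to an abelian variety which is generically finite onto its image. In this setting entire curves are well understood, thanks to Noguchi, Winkelmann and Yamanoi \cite{NWY}, Yamanoi \cite{Ya2}, and Cadorel, Deng and Yamanoi \cite{CDY}.

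\begin{theorem*}[A]
If $X$ is of log general type and has a finite morphism to a semi-abelian variety, then one proper Zariski closed subset contains all nonconstant entire curves in $X$.
\end{theorem*}

This does not give Lang's conjecture for $X$. Brody's lemma turns large disks through $p$ into an entire curve, but that curve need not pass near $p$. The difficulty goes back to Bloch \cite{Bl} and Cartan \cite{Ca}, who treated complements of hyperplanes; see \cite{EXZ} for recent progress on that case, and \cite{McQ} for surfaces. In arbitrary dimension, the closest result is due to Yamanoi, in \cite{Ya3} for abelian varieties and in \cite{Ya4} in general.

\begin{theorem*}[B]
A closed subvariety of log general type of a semi-abelian variety is pseudo-Kobayashi hyperbolic.
\end{theorem*}

To our knowledge the case of ramified coverings, even of an abelian variety, has remained open in dimension three and higher.

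Our analytic tool resembles an argument of Pau and Thomas \cite[Lemma 3]{PT}, who build on \cite{LS} and \cite{NPT}. To limit the decrease of a bounded holomorphic function along a set, they discard the points which are close to its zeros, a loss too small to matter. What remains is an inequality for a positive harmonic function, and such functions are rigid. We apply a similar scheme to a quotient $F/G$ which is only approximately holomorphic. Harnack's inequality supplies the rigidity which in \cite{PT} comes from a weak $L^1$ estimate.

\section{The main theorem}

We shall obtain the conclusion of Theorem B under the hypothesis of Theorem A. Neither theorem is used in the proof.

\begin{definition}
$\Sp(X)$ is the union of the closed subvarieties of $X$ which are not of log general type.
\end{definition}

\begin{theorem}\label{main}
Let $\pi:X\to A$ be a finite morphism from a variety to a semi-abelian variety.
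\begin{enumerate}
\item Let $K\subset X$ be compact. The family $\{f\in\Hol(\Dd,X):f(0)\in K\}$ is relatively compact in $\Hol(\Dd,X)$ if and only if $K\cap\Sp(X)=\emptyset$.
\item $\Sp(X)$ is Zariski closed, and none of its irreducible components is of log general type. In particular $\Sp(X)\neq X$ if $X$ is of log general type.
\end{enumerate}
\end{theorem}

The new statement is Part (1). Part (2) belongs to the circle of Theorem A, and we include it because the same argument proves it.

\begin{corollary}\label{lang}
A projective manifold of general type and maximal Albanese dimension is pseudo-Kobayashi hyperbolic. So is any smooth variety of log general type having a proper morphism to a semi-abelian variety which is generically finite onto its image.
\end{corollary}

\begin{corollary}\label{proj}
Let $d+1$ hypersurfaces in $\Pp^d$ form a simple normal crossing divisor of degree at least $d+2$. Then their complement is pseudo-Kobayashi hyperbolic.
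\end{corollary}

We borrow several ideas. Attaching a Zariski closure to the jets of a sequence of disks is done in \cite{Ya3}, \cite{Ya4}, although our closure is defined differently, by a rate of decrease. Lemma \ref{coset} is a form of Kolchin's theory of logarithmic derivatives \cite{Ko}. The dimension count in Section \ref{construction} adapts Yamanoi's estimate for intersections with subvarieties of codimension two \cite{Ya1}, which was applied to ramified coverings in \cite{NWY}.

\section{Reduction to one sequence of disks}

We can write $A=(\Cc^a\times(\Cc^*)^t)/\Gamma$, where the lattice $\Gamma\subset\Cc^a$ acts by translations on the first factor and by unitary characters on the second. The group $A$ acts on the projective manifold $\bar A=(\Cc^a\times(\Pp^1)^t)/\Gamma$. Let $\exp:\Cc^d\to A$ be the universal covering, with variable $w=(w',w'')\in\Cc^a\times\Cc^t$.

Tensor an ample bundle on $\Cc^a/\Gamma$ with the bundle of the divisor $\bar A\setminus A$, and let $L$ be a high power of the result. Then $L$ is very ample. In the canonical trivialization of $\exp^*L$, a basis of $H^0(\bar A,L)$ becomes a family of entire functions $\theta_\alpha$. After linear changes of $w'$ and $w''$,
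\begin{equation}\label{weight}
\log\max_\alpha|\theta_\alpha(w)|=\varphi(w)+O(1),\qquad
\varphi(w):=|w'|^2+\sum_j|\Re w''_j| .
\end{equation}
The function $\varphi$ is nonnegative and plurisubharmonic.

By Zariski's main theorem, $\pi$ extends to a finite morphism $\pi:\bar X\to\bar A$, with $\bar X$ a projective variety and $X=\pi^{-1}(A)$. The sets $U_\alpha=\{\theta_\alpha\ne0\}\subset\bar A$ and $X_\alpha=\pi^{-1}(U_\alpha)$ are affine. For now, a {\em section} is an element of some $H^0(\bar X,\pi^*L^m)$, and $\|\cdot\|$ comes from a fixed metric on $L$. If $f$ is a disk in $X$ and $\exp g=\pi\circ f$, a section $s$ gives a holomorphic function $s(f)$ on the disk, with $|s(f)|\asymp\|s\circ f\|e^{m\varphi(g)}$.

Fix a free ultrafilter on the positive integers. ``For almost all $n$'' means for $n$ in a member of it.

\begin{proposition}\label{key}
Let $f_n\in\Hol(\Dd,X)$, $\exp g_n=\pi\circ f_n$, $0<\rho<1$, and
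$$\mu_n:=\log\max_{|z|\le\rho}|g_n(z)-g_n(0)| .$$
Suppose that $\mu_n\to\infty$ and $|g_n(0)|\le\mu_n$. Then there is a closed subvariety $Y\subset X$, not of log general type, such that every section $s$ vanishing on $Y$ satisfies $\|s(f_n(0))\|\le e^{-\mu_n}$ for almost all $n$.
\end{proposition}

The next three sections prove this. We drop the index $n$. Estimates are meant for almost all $n$, with constants independent of $n$.

\section{A scale of decrease}\label{scale}

Let $\gamma(\tau)=\max_{|z|\le\tau}|g-g(0)|$, and dilate the variable so that $\gamma(1)=1$. The function $\psi(s)=\log\gamma(e^s)$ is convex and increasing, $\psi(0)=0$, and $\psi(s)\ge s$ for $s\ge0$ by Schwarz's lemma.

If $\psi(s_1)=\mu$, then $\psi$ is defined on $(s_1,s_1+\log(1/\rho))$, and the integral of $\psi'/\psi^2$ over that interval is at most $1/\mu$. So, as in Borel's growth lemma, the interval contains a point $s_*$ with $\psi'(s_*)\le\psi(s_*)^2$. Put $\Lambda=\psi(s_*)\geq\mu$ and $\delta=\Lambda^{-2}$. By convexity, $\psi$ is $\Lambda^2$-Lipschitz on $[0,s_*]$.

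For a fixed $\beta\in(1/2,1)$, let $M=\exp(\Lambda^\beta)$ and define $r$ by $\gamma(r)=M$. The preceding facts give
\begin{equation}\label{radii}
\begin{gathered}
e^{3\delta}\le r\le M,\qquad 1/\delta\le(\log M)^4,\qquad |g(0)|\le\mu\le(\log M)^2,\\
\gamma(e^\delta)\le e,\qquad \gamma(re^\delta)\le eM,\qquad \gamma(re^{-2\delta})\ge M/e^2 .
\end{gathered}
\end{equation}

\begin{definition}
A sequence of numbers, or of functions on given sets, is {\em moderate} if for each $\varepsilon>0$ it is bounded by $\exp(M^\varepsilon)$ for almost all $n$. It is {\em negligible} if for each $N$ it is bounded by $\exp(-M^N)$ for almost all $n$.
\end{definition}

Let $\calr$ be the $\Cc$-algebra of sequences of holomorphic functions generated by the components of $g'$, the $s(f)$ for all sections $s$, and all their derivatives. It has countable dimension and does not depend on $\beta$. By (\ref{weight}), (\ref{radii}) and Cauchy's estimates, each $F\in\calr$ is moderate on $\overline\Dd$, and is bounded by $\exp(CM^2)$ on $\Dd_{r'}$, where $r'=re^{\delta/2}$.

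\begin{lemma}\label{gap}
One can choose $\beta$ so that, for each $F\in\calr$, either $F$ is negligible on $\overline\Dd$, or $1/\max_{\overline\Dd}|F|$ is moderate.
\end{lemma}

\begin{proof}
Let $b(F)$ be the supremum of the $b>0$ such that $\max_{\overline\Dd}|F|\le\exp(-\exp\Lambda^b)$ for almost all $n$, and $b(F)=0$ if there are none. Each set $\{F:b(F)>b_0\}$ is a linear subspace. Hence nonzero elements with distinct values of $b(F)$ are linearly independent, and there are only countably many values. Choose $\beta$ different from all of them. The first alternative holds if $b(F)>\beta$, and the second if $b(F)<\beta$.
\end{proof}

We fix such a $\beta$.

\begin{lemma}\label{spread}
Let $F$ be holomorphic and bounded by $\exp(CM^2)$ on $\Dd_{r'}$. If $F$ is negligible on a disk of radius $\exp(-M^3)$ centered in $\overline\Dd$, then it is negligible on $\overline{\Dd}_r$.
\end{lemma}

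\begin{proof}
Map $\Dd_{r'}$ conformally onto $\Dd$, sending the center of the small disk to $0$. The image of the small disk contains $\{|z|\le\exp(-M^4)\}$, and that of $\overline\Dd_r$ lies in $\{|z|\le1-c\delta^2\}$. By the three circles theorem, a bound $\exp(-M^N)$ on the first set gives $\exp(CM^2-M^{N-5})$ on the second.
\end{proof}

Let $\caln$ be the set of those $F\in\calr$ which are negligible on $\overline\Dd$, or equivalently on $\overline\Dd_r$. It is an ideal, stable under differentiation by Cauchy's estimates.

\begin{lemma}\label{prime}
The ideal $\caln$ is prime. If $F,G\in\calr$, $G\notin\caln$ and $F'G-FG'\in\caln$, there is a moderate sequence of numbers $c$ such that $F-cG$ is negligible on $\overline\Dd_r$.
\end{lemma}

\begin{proof}
Let $G\notin\caln$, and let $|G|$ attain its maximum over $\overline\Dd$ at $z_0$. By Lemma \ref{gap} and the bound on $G'$, the function $1/G$ is moderate on the disk of center $z_0$ and radius $\exp(-M^3)$. If $FG\in\caln$, then $F$ is negligible on this disk, so $F\in\caln$ by Lemma \ref{spread}.

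If $F'G-FG'\in\caln$, put $c=F(z_0)/G(z_0)$, which is moderate. On the same disk $(F/G)'$ is negligible, hence so is $F-cG$. Lemma \ref{spread} applies again.
\end{proof}

Thus the field of fractions $\Kk$ of $\calr/\caln$ is an extension of $\Cc$, with a derivation $D$ induced by $d/dz$. Let $\xi\in\Kk^d$ be the class of $g'$, and $\Theta_\alpha\in\Kk$ that of $\theta_\alpha(g)$.

The theta functions of $w'$ alone are sections of $L$ with common zero set $\bar A\setminus A$, and the maximum of their moduli is bounded below. So they do not all give $0$ in $\Kk$. The homomorphism $s\mapsto s(f)$ therefore defines a point $x\in X(\Kk)$.

{\em We let $Y\subset X$ be the Zariski closure of $x$ over $\Cc$.} If $s$ vanishes on $Y$, then $s(f)\in\caln$, so $\|s(f(0))\|\le e^{-\mu}$. To prove Proposition \ref{key}, it remains to show that $Y$ is not of log general type.

Put $y=\pi(x)$, and let $\partial_i$ be the invariant vector field $\partial/\partial w_i$, which is regular on $\bar A$. The chain rule gives
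\begin{equation}\label{chain}
D(h(y))=\sum_i\xi_i\,(\partial_ih)(y)
\end{equation}
for every rational function $h$ on $A$ which is regular at $y$.

\section{Decrease away from the zeros}

Let $Q\subset\Kk$ be the ring generated by the constants of $D$ and all the $D^j\xi_i$. Call $\alpha$ {\em admissible} if $\Theta_\alpha\ne0$. For such $\alpha$, let $T_\alpha$ be the ring generated by $Q$ and all the $D^j(h(x))$, where $h\in\calo(X_\alpha)$ and $j\ge0$.

The next lemma says that no nonzero element of $\Kk$ decreases like $e^{-\varphi(g)}$. It is here that the argument resembles \cite{PT}.

\begin{lemma}\label{harm}
There are no $\lambda\in\Kk\setminus\{0\}$ and $N\ge1$ such that $\lambda\Theta_\alpha^N$ is integral over $T_\alpha$ for every admissible $\alpha$.
\end{lemma}

\begin{proof}
Let $E_\alpha$ be the set of $z\in\overline\Dd_r$ where $|\theta_\alpha(g(z))|$ is the largest of the $|\theta_{\alpha'}(g(z))|$. These sets cover $\overline\Dd_r$. By (\ref{weight}), $E_\alpha$ is empty unless $\alpha$ is admissible.

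We first bound the generators of $T_\alpha$. By (\ref{radii}), the derivatives of $g$ are moderate on $\overline\Dd_r$, and $|g'|\le CM/\delta$ on $\Dd_{r'}$. For $z\in E_\alpha$, the point $\pi(f(z))$ lies in a fixed compact subset of $U_\alpha$. On the disk of center $z$ and radius $M^{-2}$, $\pi\circ f$ differs from $\pi(f(z))$ by translations tending to the identity. Since $\pi$ is proper, $f$ maps that disk into a fixed compact subset of $X_\alpha$. By Cauchy's estimates, each $(h\circ f)^{(j)}$ with $h\in\calo(X_\alpha)$ is moderate on $E_\alpha$. This function is an element of $\calr$ divided by a power of $\theta_\alpha(g)$.

Suppose that $\lambda$ and $N$ exist, and choose an equation of integral dependence for each admissible $\alpha$. These equations involve finitely many constants of $D$, which we write as fractions of elements of $\calr$. Write $\lambda=F/G$, with $F,G\in\calr\setminus\caln$. We may assume that $G$ is a multiple of the denominators of those fractions and of each admissible $\theta_\alpha(g)$. Now discard a neighborhood of the zeros of $G$, keeping
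$$E=\{z\in\overline\Dd_r:|G(z)|\ge\exp(-M^5)\}.$$

On $E$ all our denominators are at least $\exp(-M^6)$ in modulus. Hence the equations hold pointwise on $E$ up to negligible errors, and by Lemma \ref{prime} the fractions representing constants are moderate on $E$. So on $E\cap E_\alpha$ the function $\theta_\alpha(g)^NF/G$ satisfies a monic equation with moderate coefficients, and is itself moderate. By (\ref{weight}),
\begin{equation}\label{decrease}
\log|F/G|\le M^{1/2}-\varphi(g)\quad\mbox{on }E.
\end{equation}

Let $u$ be the harmonic function on $\Dd_r$ with boundary values $\varphi(g)$. Then $0\le\varphi(g)\le u\le CM^2$. The function
$$v=\log|F/G|+u+M^{-2}\log|G|$$
is upper semicontinuous on $E$ and subharmonic in its interior. At a boundary point of $E$, there are two cases. If $|z|=r$, then $v\le M^{1/2}+C$ by (\ref{decrease}). If $|G(z)|=\exp(-M^5)$, then $v\le M^{1/2}+CM^2-M^3<0$. So the discarded set has no effect, and $v\le M^{1/2}+C$ on $E$.

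Let $|FG|$ attain its maximum over $\overline\Dd$ at $z_0$. By Lemmas \ref{gap} and \ref{prime}, the numbers $F(z_0)$, $G(z_0)$ and their inverses are moderate. Thus $z_0\in E$ and $u(z_0)\le 2M^{1/2}$. Harnack's inequality gives
$$\varphi(g)\le u\le C\delta^{-2}M^{1/2}\quad\mbox{on }\Dd_{re^{-\delta}} .$$
This bounds the first $a$ components of $g$ and the real parts of the others. By the Borel--Carath\'eodory inequality, $\gamma(re^{-2\delta})\le C\delta^{-3}M^{1/2}$, which contradicts (\ref{radii}).
\end{proof}

\section{Construction of a decreasing function}\label{construction}

This section is purely algebraic. Together with Lemma \ref{harm}, the following statement completes the proof of Proposition \ref{key}.

\begin{proposition}\label{exists}
If $Y$ is of log general type, there are $\lambda\in\Kk\setminus\{0\}$ and $N\ge1$ such that $\lambda\Theta_\alpha^N$ is integral over $T_\alpha$ for every admissible $\alpha$.
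\end{proposition}

Let $\Omega$ be an algebraic closure of $\Kk$. The derivation $D$ extends uniquely to $\Omega$. Its field of constants $\Omega_0$ is algebraically closed, and algebraic over the constants of $\Kk$. Let $k\subset\Omega$ be the algebraic closure of the field of fractions of $Q$. It is stable under $D$ and contains $\Omega_0$ and the $\xi_i$.

Let $X'\subset X_k$ and $V\subset A_k$ be the Zariski closures of $x$ and $y$ over $k$. Then $X'\to V$ is finite and surjective. By (\ref{chain}), the field $k(V)=k(y)$ is stable under $D$, hence so is its finite extension $k(X')=k(x)$.

For $\eta\in k^d$, consider the derivation $D\otimes1+\sum\eta_i\partial_i$ of the structure sheaf of $A_k$. Call a closed set {\em $\eta$-stable} if its ideal is preserved, and use the same terms over $\Omega$. The following facts are standard in characteristic zero.
\begin{itemize}
\item The radical of a stable ideal is stable. Components and intersections of $\eta$-stable sets are $\eta$-stable.
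\item If $Z_1$ is $\eta_1$-stable and $Z_2$ is $\eta_2$-stable, the closure of $Z_1-Z_2$ is $(\eta_1-\eta_2)$-stable, because subtraction is a homomorphism defined over the constants.
\item A closed set is $0$-stable exactly when it is defined over $\Omega_0$.
\end{itemize}
By (\ref{chain}), the point $y$ and the variety $V$ are $\xi$-stable.

\begin{lemma}\label{coset}
$V$ has no nonempty proper $\xi$-stable closed subset, and is a translate of a semi-abelian subvariety $B$ defined over $\Omega_0$.
\end{lemma}

\begin{proof}
Let $Z\subset V$ be a minimal nonempty $\xi$-stable closed set. Over $\Omega$, the set $y-Z$ is $0$-stable, so it has a point $c\in A(\Omega_0)$. Then $y\in Z+c$. Since $Z+c$ is defined over $k$, it contains $V$. Comparing dimensions, $Z=V$.

The closure $B$ of $V-V$ is $0$-stable, so the $\Omega_0$-points of $V-V$ are dense in $B$. For such a point $c$, the set $V\cap(V+c)$ is nonempty and $\xi$-stable, so $V+c=V$. Therefore $B$ is the stabilizer of $V$, and $V$ is a coset of $B$.
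\end{proof}

The next lemma turns vanishing to high order in the direction of $D$ into divisibility. A differential subalgebra is one which is stable under $D$.

\begin{lemma}\label{divide}
Let $S\subset k(x)$ be a differential $k$-subalgebra and $u\in k(x)$. Let $a\in S$ be such that $au\in S$ and $a,Da,\dots,D^ea$ generate the unit ideal. Let $P\in S$ satisfy $(D^jP)u\in S$ for $0\le j\le l$, where $l=(e+1)m+e$. Then $Pu^m$ is integral over $S$.
\end{lemma}

\begin{proof}
By Leibniz's rule and induction on $j$, $(D^iP)(D^ju)\in S$ for $i+j\le l$. In particular $PD^ju\in S$ for $j\le l$.

It is enough to prove $|Pu^m|\le1$ for every valuation, of any rank and written multiplicatively, with $|S|\le1$. We may assume $|u|>1$. In the divisible hull of the value group put $\tau=|u|^{-1/(e+1)}<1$. Let $a_i=D^ia/i!$ and $u_j=D^ju/j!$.

Let $i_0$ be the least index maximizing $|a_i|\tau^i$. Since $|a_i|=1$ for some $i\le e$, we have $i_0\le e$ and $|a_{i_0}|\tau^{i_0}\ge\tau^e$. Let $j_0$ be the least index maximizing $|u_j|\tau^j$ among $0\le j\le l$.

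Suppose that $j_0\le l-e$, and put $q=i_0+j_0\le l$. In the sum $D^q(au)/q!=\sum_{i+j=q}a_iu_j$, the term $a_{i_0}u_{j_0}$ is strictly larger than the others. The sum belongs to $S$, so
$$1\ge|a_{i_0}u_{j_0}|\tau^q\ge\tau^e|u|>1,$$
which is absurd. Thus $j_0>(e+1)m$, and $|u_{j_0}|\ge|u|\tau^{-j_0}\ge|u|^m$. Since $|Pu_{j_0}|\le1$, we are done.
\end{proof}

An element $w$ of the field of fractions of a domain $S$ is {\em almost integral} over $S$ if there is $c\ne0$ with $cw^j\in S$ for all $j\geq 0$. These elements form an integrally closed ring. If $S$ is a differential $k$-algebra, this ring is stable under $D$, by a theorem of Seidenberg \cite{Se}. Indeed, let $\hat w=\sum_j (D^jw)t^j/j!$. Then $\hat c\,\hat w^j\in S[[t]]$ for all $j$, so $c\,\hat c\,(\hat w-w)^j\in S[[t]]$, and the coefficient of $t^j$ is $c^2(Dw)^j$.

\begin{proof*}{\it Proof of Proposition \ref{exists}:}

Let $S_\alpha\subset k(x)$ be the $k$-algebra generated by $T_\alpha$. It is a differential algebra with field of fractions $k(x)$. We shall find $\lambda_0\in\Omega\setminus\{0\}$ such that
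\begin{equation}\label{goal}
\lambda_0\Theta_\alpha\mbox{ is integral over }S_\alpha\mbox{ for every admissible }\alpha .
\end{equation}

This suffices. The automorphisms of $\Omega$ over $\Kk$ preserve $S_\alpha$ and fix $\Theta_\alpha$. So if $\lambda_1\in\Kk$ is the product of the $N$ conjugates of $\lambda_0$, then $\lambda_1\Theta_\alpha^N$ is integral over $S_\alpha$. In turn, $S_\alpha$ is integral over the localization of $T_\alpha$ at $Q\setminus\{0\}$. We take $\lambda=q\lambda_1$, for a suitable $q\in Q\setminus\{0\}$.

If $V$ is a point, the ratios of the admissible $\Theta_\alpha$ lie in $k$, and the inverse of any one of them satisfies (\ref{goal}). Assume from now on that $\nu=\dim V\ge1$.

\medskip\noindent{\it Step 1. A compactification.}
Choose a reduced divisor $E\subset V$ containing the images of the prime divisors along which the normalization of $X'$ is ramified over $V$. Identify $V$ with $B_k$ by a translation. Then $D$ becomes the sum of $D\otimes1$ and an invariant vector field on $B_k$.

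Each smooth projective fan for the maximal torus of $B$ gives a smooth projective equivariant compactification $\tilde V$. It is a bundle of toric varieties over the abelian quotient of $B$, and is defined over $\Omega_0$. So $D$ acts on $\calo_{\tilde V}$ and preserves the orbits.

We take the fan so fine that $V\to A_k$ extends to a morphism $\iota:\tilde V\to\bar A_k$, and that the closure $\bar E$ contains no orbit. The latter holds once the fan refines the normal fan of the Newton polytope of $E$. Indeed, locally over the abelian quotient, $E$ is defined by a Laurent polynomial. On the chart of a cone, this polynomial divided by a vertex monomial is regular, and restricts on each orbit to a nonzero partial sum.

If a closed set stable under $D$ meets an orbit, its preimage under the map from $B$ onto that orbit is stable. By Lemma \ref{coset} this preimage is all of $B$, so the set contains the orbit. Consequently
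\begin{equation}\label{nostable}
\bar E\mbox{ contains no nonempty closed set stable under }D .
\end{equation}

\medskip\noindent{\it Step 2. A section with poles on the ramification.}
Since $x$ is a generic point of $Y$ over $\Cc$, the variety $X'$ is the geometric generic fiber of a family of closed subvarieties covering a dense subset of $Y$. It is well known that $X'$ is then of log general type. (Cut down the parameter space until the total space is generically finite over $Y$, and apply the easy addition inequality \cite[Chapter 11]{Ii}.)

Let $\varpi:W\to\tilde V$ be the normalization of $\tilde V$ in $k(x)$, and let $H$ be ample on $\tilde V$. Over $V$, $W$ is the normalization of $X'$. By bigness, a log resolution of $W$ carries a nonzero logarithmic pluricanonical form with values in the pull-back of $H^{-1}$. Divide it by the corresponding power of the pull-back of the invariant volume form of $V$.

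That pull-back generates the logarithmic canonical sheaf along the prime divisors of $W$ over $\tilde V\setminus V$, and along those over $V$ where $\varpi$ is unramified. So we obtain a nonzero rational section $u$ of $\varpi^*H^{-1}$ whose poles all lie on ramified prime divisors over $\bar E$.

\medskip\noindent{\it Step 3. The denominators of $u$ have codimension two.}
Fix a finite affine cover of $\tilde V$ by sets $U$ on which $H$ is trivial and $\bar E$ is principal, and such that each $\iota^{-1}(U_\alpha)$ is a union of members. We write $u_U$ for $u$ in the chosen trivialization, and likewise for other sections.

Let $\cals(U)\subset k(x)$ be the differential algebra generated by $\calo(\varpi^{-1}U)$, and put
$$\calj(U)=\{a\in\calo(U):au_U\in\cals(U)\}.$$
Both constructions commute with localization, so the $\calj(U)$ define a closed subscheme $Z\subset\tilde V$. Since $W$ is normal, some power $a_U$ of an equation of $\bar E$ lies in $\calj(U)$. Hence $Z$ is supported in $\bar E$. By (\ref{nostable}), there is an integer $e$ such that $a_U,Da_U,\dots,D^ea_U$ generate $\calo(U)$ for each $U$.

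We claim that $\dim Z\le\nu-2$. Let $\zeta$ be the generic point of a component of $\bar E$, and $b$ a uniformizer at $\zeta$. By (\ref{nostable}), $Db$ is a unit at $\zeta$. The ring $\cals_\zeta$ contains the semilocal principal ideal domain $R=(\varpi_*\calo_W)_\zeta$, and has the same field of fractions. So it is the intersection of those localizations of $R$ which contain it.

Suppose that the localization at a prime element $t$ contains $\cals_\zeta$. Write $b=\epsilon t^q$, with $\epsilon\in R$ prime to $t$. Then $Db\in t^{q-1}\cals_\zeta$, which forces $q=1$. Thus $\varpi$ is unramified at $t$, and $u$ has no pole there. It follows that $u_U\in\cals_\zeta$, that is, $\zeta\notin Z$.

\medskip\noindent{\it Step 4. An auxiliary section.}
Let $N_j$ be the set of $P\in H^0(\tilde V,H^{m-1})$ such that $D^iP_U\in\calj(U)$ for all $U$ and all $i<j$. By Leibniz's rule it is a $k$-vector space, and for $P\in N_j$ the classes of the $D^jP_U$ modulo $\calj$ glue to a section of $H^{m-1}|_Z$. The resulting map on $N_j$ is $k$-linear, with kernel $N_{j+1}$. Therefore, with $l=(e+1)m+e$,
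$$\dim N_{l+1}\ge h^0(\tilde V,H^{m-1})-(l+1)\,h^0(Z,H^{m-1})\ge cm^\nu-Cm^{\nu-1}.$$
Fix $m$ large and a nonzero $P\in N_{l+1}$. Then $\sigma=Pu^m$ is a nonzero rational section of $\varpi^*H^{-1}$. By Lemma \ref{divide}, $\sigma_U$ is integral over $\cals(U)$ for each $U$.

\medskip\noindent{\it Step 5. Return to $X$.}
For $U\subset\iota^{-1}(U_\alpha)$, let $S_{U,\alpha}$ be the differential algebra generated by $S_\alpha$ and $\calo(U)$. As $\calo(U)$ is stable under $D$, this is just the ring they generate.

The elements of $\calo(\varpi^{-1}U)$ are integral over $\calo(U)$. By Seidenberg's theorem, all elements of $\cals(U)$ are then almost integral over $S_{U,\alpha}$, and so is $\sigma_U$. Hence there is a nonzero $c_{U,\alpha}\in S_{U,\alpha}$ with $c_{U,\alpha}\sigma_U^j\in S_{U,\alpha}$ for all $j$. Since $k(x)$ is algebraic over $k(V)$, we may replace $c_{U,\alpha}$ by a multiple lying in $\calo(U)\setminus\{0\}$.

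For $j$ large, $H^j\otimes\iota^*L^{-1}$ has a nonzero section $c$ which is divisible on $U$ by $c_{U,\alpha}$, for all pairs $(U,\alpha)$. Then $c\sigma^j$ is a rational section of the pull-back of $L^{-1}$. The rational functions $c\sigma^j\theta_\alpha$ can be written $\lambda_0\Theta_\alpha$, with $\lambda_0\in\Omega\setminus\{0\}$ independent of $\alpha$. By construction, $\lambda_0\Theta_\alpha\in S_{U,\alpha}$.

Finally, consider a valuation ring of $k(x)$ containing $S_\alpha$. It has a center on the projective variety $\tilde V$, and this center lies over $U_\alpha$. So the ring contains some $S_{U,\alpha}$, and hence $\lambda_0\Theta_\alpha$. This proves (\ref{goal}).
\end{proof*}

\section{Proof of the main theorem}

\begin{proof*}{\it Proof of sufficiency in Theorem \ref{main} (1):}

Let $K\cap\Sp(X)=\emptyset$ and $f_n(0)\in K$. Choose the lifts $g_n$ with $g_n(0)$ bounded. Suppose that the $g_n$ are not uniformly bounded on some $\overline\Dd_\rho$. Along a subsequence, $f_n(0)\to p\in K$ and Proposition \ref{key} applies. Every section vanishing on $Y$ vanishes at $p$, so $p\in Y\subset\Sp(X)$, a contradiction.

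Thus the $g_n$ are locally bounded, hence equicontinuous, and the $f_n$ map each $\overline\Dd_\rho$ into a fixed compact subset of $X$. Since $\pi$ is finite, over a compact set the components of the preimages of small balls are uniformly small. So the $f_n$ are equicontinuous too, and Ascoli's theorem concludes.
\end{proof*}

\begin{proof*}{\it Proof of necessity in Theorem \ref{main} (1):}

We use Kawamata's structure theorem \cite[Theorem 27]{Ka}. A normal variety which is finite over a semi-abelian variety has a finite \'etale cover which is a fiber bundle with semi-abelian fibers, over a base whose dimension is the logarithmic Kodaira dimension of the variety.

Apply this to the normalization of a subvariety which is not of log general type. The fibers have positive dimension. So each $p\in\Sp(X)$ is the value at $0$ of a nonconstant entire curve $f$ in $X$. The disks $z\mapsto f(nz)$ have no convergent subsequence.
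\end{proof*}

\begin{proof*}{\it Proof of Theorem \ref{main} (2):}

Let $Z$ be an irreducible component of the Zariski closure of $\Sp(X)$. It has positive dimension. Choose a sequence $p_n\in Z\cap\Sp(X)$ which is Zariski dense in $Z$. Choose the ultrafilter so that each nonempty Zariski open subset of $Z$ contains $p_n$ for almost all $n$.

If a section $s$ does not vanish on $Z$, then $s(p_n)\ne0$ for almost all $n$. Call two such sections of the same degree equivalent if the ratio of their norms at $p_n$ has a finite nonzero limit along the ultrafilter. Pairwise inequivalent sections are linearly independent, so in all there are countably many classes. A diagonal argument gives numbers $\varepsilon_n>0$ such that each section not vanishing on $Z$ satisfies $\|s(p_n)\|\ge\varepsilon_n$ for almost all $n$.

Take nonconstant entire curves through the $p_n$. Dilating them, we get disks with $f_n(0)=p_n$ and $\mu_n>\max(n,|g_n(0)|,\log(1/\varepsilon_n))$. For the subvariety $Y$ given by Proposition \ref{key}, every section vanishing on $Y$ vanishes on $Z$. Hence $Z\subset Y\subset\Sp(X)$, and so $Z=Y$.
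\end{proof*}

\section{Comparison with the Kobayashi pseudodistance}

\begin{lemma}\label{dist}
Under the hypotheses of Theorem \ref{main}, $d_X(p,q)>0$ whenever $p\notin\Sp(X)$ and $q\ne p$.
\end{lemma}

\begin{proof}
Give $A$ an invariant Hermitian metric. For small $\varepsilon$, the preimage of the closed ball of center $\pi(p)$ and radius $\varepsilon$ is a disjoint union of small compact neighborhoods of the points over $\pi(p)$. Let $K$ be the one containing $p$. We may assume that $K$ misses $q$ and the closed set $\Sp(X)$.

By Theorem \ref{main} and M\"obius invariance, $(1-|z|^2)|(\pi\circ f)'(z)|\le C$ whenever $f\in\Hol(\Dd,X)$ and $f(z)\in K$. A chain of disks from $p$ to $q$ gives a path which leaves $K$. Before it does, its image in $A$ has length at least $\varepsilon$. So $d_X(p,q)\ge\varepsilon/C$.
\end{proof}

\begin{proof*}{\it Proof of Corollary \ref{lang}:}

Take the Stein factorization $X\to X_0\to A$. The first map is proper and birational and the second is finite, so $X_0$ is of log general type. Let $\Delta\subset X$ be the preimage of the union of $\Sp(X_0)$ and the closed set over which $X\to X_0$ is not an isomorphism. By Theorem \ref{main} (2), $\Delta$ is a proper Zariski closed subset.

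If $p\notin\Delta$ and $q\ne p$, their images in $X_0$ are distinct. Holomorphic maps do not increase the pseudodistance, so Lemma \ref{dist} gives $d_X(p,q)>0$.
\end{proof*}

\begin{proof*}{\it Proof of Corollary \ref{proj}:}

Raise the equations of the hypersurfaces to powers so that they have the same degree. They have no common zero, so they define a finite map $\Pp^d\to\Pp^d$, and the complement is the preimage of $(\Cc^*)^d$. Its logarithmic canonical bundle is ample by the assumption on the degree. Corollary \ref{lang} applies.
\end{proof*}

For open varieties two points are left aside. We need the morphism to $A$ to be proper, which \cite{CDY} does not require for entire curves. We also keep $f(0)$ in a compact subset of $X$, whereas for subvarieties of $A$ the results of \cite{Ya4} allow it to approach the boundary. Neither restriction arises for projective varieties.

\end{document}
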